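\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divg}{div}
\newcommand{\onabla}{\overline{\nabla}}
\newcommand{\oGamma}{\overline{\Gamma}}
\newcommand{\oP}{\overline{P}}
\newcommand{\og}{\overline{g}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

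\begin{document}

\title{Sharp Sobolev trace inequalities for the $\sigma_k$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\sigma_k$-curvature; Sobolev trace inequality; Lebedev--Milin inequality; G{\aa}rding eigenvalue; moving spheres}

\begin{abstract}
We prove the sharp Sobolev trace and Lebedev--Milin inequalities for the $\sigma_k$-curvature on the Euclidean $(n+1)$-ball conjectured by Case and Wang, for all $k\leq\frac{n+1}{2}$. We also prove a sharp reverse inequality for $\frac{n+1}{2}<k\leq n+1$. In each case only flat metrics give equality. Our ellipticity assumption is weaker than the conjectured one, which is the closed positive $(k-1)$-cone. The inequalities fail in the positive $(k-2)$-cone.
\end{abstract}
\maketitle

\section{Introduction}

Let $B^{n+1}$, $n\geq2$, be the closed Euclidean unit ball. Let $g$ be a smooth metric on $B^{n+1}$ conformal to $dx^2$, and let $\og$ be the metric it induces on $S^n$. Escobar's trace inequality~\cite{Escobar} bounds the volume of $\og$ in terms of the scalar curvature $R$ and the mean curvature $H$:
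\begin{equation}\label{eqn:escobar}
 \frac{1}{2n}\int_{B^{n+1}}R\,\dvol_g+\oint_{S^n}H\,\dvol_{\og}\geq\omega_n^{\frac1n}\Vol_{\og}(S^n)^{\frac{n-1}{n}} .
\end{equation}
Here $\omega_n$ is the volume of the unit $n$-sphere, and $H=1$ for $dx^2$. The extremals are the flat metrics. On the disk, the Lebedev--Milin inequality plays the same role~\cite{OPS}.

The integrands in~\eqref{eqn:escobar} are the first members of two families. Let $P=\frac1{n-1}(\Ric-\frac{R}{2n}g)$ be the Schouten tensor and $P^\top$ its restriction to $TS^n$. Viaclovsky's \emph{$\sigma_k$-curvature}~\cite{Viaclovsky} is $\sigma_k(g^{-1}P)$, where $\sigma_k$ denotes the $k$-th elementary symmetric function of the eigenvalues. Its boundary partner was found by S.~Chen~\cite{Chen09}; in our setting it is (see~\cite{CW18})
\begin{equation}\label{eqn:Hk}
 H_k=\sum_{j=0}^{k-1}\frac{(n-j)!}{(n+1-k)!\,(2k-2j-1)!!}H^{2k-2j-1}\sigma_j(P^\top).
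\end{equation}
For $dx^2$ this equals $c_{n,k}:=\frac{n!}{(n+1-k)!(2k-1)!!}$. Set
\[ \mS_k(g):=\int_{B^{n+1}}\sigma_k^g\,\dvol_g+\oint_{S^n}H_k^g\,\dvol_{\og}. \]
If $2k=n+1$, then $\mS_k$ is constant, and its place is taken by
\[ \mF_k(e^{2u}dx^2):=\int_0^1\left\{\int_{B^{n+1}}u\,\sigma_k^{g_s}\,\dvol_{g_s}+\oint_{S^n}u\,H_k^{g_s}\,\dvol_{\og_s}\right\}ds,\quad g_s:=e^{2su}dx^2 . \]

Case and Wang~\cite[Conjectures~1.1 and~1.2]{CW20} conjectured that, for $2k\leq n+1$ and fixed boundary volume, the flat metrics are exactly the minimizers of $\mS_k$, respectively $\mF_k$, in
\[ \mC_{k-1}:=\left\{g\in[dx^2] : \sigma_j^g\geq0,\ H_j^g>0,\ 1\leq j\leq k-1\right\}. \]
For $k=2$ they proved a trace inequality with a non-sharp constant, and they showed that local minimizers lying in $\mC_1$ are flat when $n=3,4,5$. Earlier they had classified the critical points in the closed positive $k$-cone under a pinching condition on $H$~\cite{CW18}. That condition was recently removed by Wu~\cite{Wu} for $k=2$, and by X.~Chen and Wei~\cite{ChenWei} for all $k$. These results identify a smooth minimizer if there is one. They do not produce one, and the Euler equation is degenerate, with a second-order boundary condition. As far as we know, the conjectured inequalities were open for every $k\geq2$.

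More is known on the closed sphere. There the sharp inequalities for the total $\sigma_k$-curvature were proved in the positive $k$-cone by Guan and G.~Wang~\cite{GuanWang}, and extended to the positive $(k-1)$-cone by Ge and G.~Wang~\cite{GeWang} and by Ge, G.~Wang and Wei~\cite{GWW}.

In this article we prove both conjectures, for a larger class of metrics and a larger range of $k$. If $A$ is a symmetric matrix, then $t\mapsto\sigma_k(A+tI)$ has only real roots. Let $\Lambda_k$ be the set of those $A$ for which at most one root, counted with multiplicity, is positive. Put
\[ \mM_k:=\left\{g\in[dx^2] : g^{-1}P\in\Lambda_k\text{ on }B^{n+1},\ H\geq0\text{ on }S^n\right\}. \]
Then $\mC_{k-1}\subset\mM_k$ by Lemma~\ref{lem:algebra}. For example, $A\in\Lambda_2$ if and only if $\sigma_1(A)\geq0$ or $\sigma_2(A)\leq0$, so $\Lambda_2$ imposes no sign on the trace.

\begin{thm}\label{thm:main}
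 Let $n\geq2$, let $2\leq k\leq n+1$, and let $g\in\mM_k$. If $2k<n+1$, then
 \[ \mS_k(g)\geq c_{n,k}\,\omega_n^{\frac{2k-1}{n}}\Vol_{\og}(S^n)^{\frac{n+1-2k}{n}} . \]
 If $2k>n+1$, then the reverse inequality holds. In either case equality holds if and only if $g$ is flat.
\end{thm}

\begin{thm}\label{thm:critical}
 Let $n+1=2k\geq4$ and let $g\in\mM_k$. Then
 \[ \mF_k(g)\geq\frac{2^{(n+1)/2}}{n(n+1)}\,\omega_n\log\frac{\Vol_{\og}(S^n)}{\omega_n}, \]
 and equality holds if and only if $g$ is flat.
\end{thm}

The constant in Theorem~\ref{thm:critical} equals $c_{n,k}\omega_n/n$, the only value compatible with scaling. (The exponent $(n+1)/2$ is misprinted as $(n+1)/n$ in the arXiv version of~\cite{CW20}.) The index $k-1$ in the conjectures cannot be lowered:

\begin{thm}\label{thm:failure}
 Let $n\geq2$ and $2\leq k\leq n+1$. The inequalities of Theorems~\ref{thm:main} and~\ref{thm:critical} fail for some $g\in\mC_{k-2}$ with $H>0$.
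\end{thm}

On the closed sphere, such examples are given for $k=2$ in~\cite{GWW}, where they are expected to exist for $k\geq3$. Our construction is local and applies there as well.

We do not solve the degenerate boundary value problem. Instead we double the metric and prove a trace inequality for the equator of $S^{n+1}$, in two steps. The first replaces a metric with $g^{-1}P\in\Lambda_k$ by a larger one in the positive $k$-cone, at arbitrarily small cost in energy. It uses an exponential penalization like that of Berman~\cite{Berman}. The second replaces the volume of the equator by a smooth subcritical integral, and decreases the energy by a scheme modeled on the Ricci iteration~\cite{Rubinstein}. The integral is chosen so that moving spheres (cf.\ \cite{BN,LiLi}) force the limit to be rotationally symmetric. For such metrics the inequality is elementary.

Section~\ref{sec:bg} contains the algebraic and variational preliminaries. The two steps above occupy Sections~\ref{sec:envelope} and~\ref{sec:sphere}. In Section~\ref{sec:ball} we return to the ball and also prove Theorem~\ref{thm:failure}. In Section~\ref{sec:classification} we treat equality and complete the proofs of Theorems~\ref{thm:main} and~\ref{thm:critical}.

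\section{Background}\label{sec:bg}

Throughout, $N:=n+1\geq3$, $2\leq k\leq N$, and $m:=N-2k$.

\subsection{G{\aa}rding eigenvalues}

Let $A$ be a symmetric $N\times N$ matrix. The Newton tensors $T_j(A):=\partial\sigma_{j+1}/\partial A$ satisfy $\tr T_j=(N-j)\sigma_j$ and $\lp T_j,A\rp=(j+1)\sigma_{j+1}$. If $e$ is a unit vector and $A^\top$ is the restriction of $A$ to $e^\perp$, then
\begin{equation}\label{eqn:rank_one}
 \sigma_{j+1}(A+t\,e\otimes e)=\sigma_{j+1}(A)+t\,T_j(e,e),\qquad T_j(e,e)=\sigma_j(A^\top).
\end{equation}
Define the \emph{G{\aa}rding eigenvalues} $\mu_1(A)\leq\dots\leq\mu_k(A)$ by
\[ \sigma_k(A+tI)=\binom Nk\prod_{i=1}^k\bigl(t+\mu_i(A)\bigr). \]
For $j\leq k$, the number $\sigma_j(A)$ is a positive multiple of $\sigma_j(\mu_1,\dots,\mu_k)$. Thus
\[ \Gamma_k:=\{\sigma_1,\dots,\sigma_k>0\}=\{\mu_1>0\},\qquad\Lambda_k=\{\mu_2\geq0\}. \]
We use the following standard facts~\cite{CNS,Garding,HL}. The cone $\Gamma_k$ is convex and contains the positive definite matrices. On it $\log\sigma_k$ is concave, $T_{k-1}>0$, and Maclaurin's inequalities hold. Finally, by G{\aa}rding's monotonicity theorem,
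\begin{equation}\label{eqn:monotone}
 \mu_i(A+A')\geq\mu_i(A)\qquad\text{for all $i$, all $A$, and all $A'\in\oGamma_k$}.
\end{equation}

\begin{lem}\label{lem:algebra}
 \begin{enumerate}
  \item We have $\oGamma_{k-1}\subset\Lambda_k$ and $\Lambda_k+\oGamma_k\subset\Lambda_k$. Moreover, $\sigma_k\leq0$ on $\Lambda_k\setminus\Gamma_k$.
  \item The polynomial $\sigma_{k-1}(A^\top+tI)$ has no more positive roots than $\sigma_k(A+tI)$.
  \item If $1\leq j<N$ and $\sigma_{j+1}(A)=0$, then $T_j(A)$ is semidefinite.
 \end{enumerate}
\end{lem}

\begin{proof}
 (1) The derivative of $\sigma_k(A+tI)$ is $(N-k+1)\sigma_{k-1}(A+tI)$, so the first claim is Rolle's theorem. The second is~\eqref{eqn:monotone}. The third holds because $\mu_1\leq0\leq\mu_2$ on $\Lambda_k\setminus\Gamma_k$.

 (2) By~\eqref{eqn:rank_one}, the real-rooted polynomials $s^{-1}\sigma_k(A+s\,e\otimes e+tI)$ converge to $\sigma_{k-1}(A^\top+tI)$ as $s\to\infty$. Apply~\eqref{eqn:monotone} and Hurwitz's theorem.

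 (3) As a function of two eigenvalues $x,y$, write $\sigma_{j+1}=\alpha+\beta(x+y)+\gamma xy$. The product of the corresponding eigenvalues of $T_j$ is
 \[ (\beta+\gamma y)(\beta+\gamma x)=\beta^2-\alpha\gamma+\gamma\sigma_{j+1}. \]
 Newton's inequality for the remaining eigenvalues gives $\beta^2\geq\alpha\gamma$.
\end{proof}

\subsection{The functionals}

Let $g_0$ be the round metric on $S^N\subset\bR^{n+1}\times\bR$ and let $h$ be the last coordinate. We identify $B^{n+1}$ with $S^N_+=\{h\geq0\}$, so that $dx^2=(1+h)^{-2}g_0$. If $\eta$ is the outward unit normal of $g$, then
\begin{equation}\label{eqn:change}
 P^{e^{-2\phi}g}=P+\nabla^2\phi+d\phi\otimes d\phi-\tfrac12|\nabla\phi|^2g,\qquad H^{e^{-2\phi}g}=e^\phi(H-\eta\phi).
\end{equation}
We write $g_u:=e^{-2u}g_0$, and we use $g_0$ to regard its Schouten tensor
\[ A[u]:=\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g_0+\tfrac12g_0 \]
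as a matrix. Thus $\sigma_k^{g_u}=e^{2ku}\sigma_k(A[u])$. Since $vA[\log v]=\nabla^2v-\frac{|\nabla v|^2}{2v}g_0+\frac v2g_0$, the convexity of $(v,p)\mapsto|p|^2/v$ gives the well-known inequality
\begin{equation}\label{eqn:superadditive}
 (v_1+v_2)A[\log(v_1+v_2)]\geq v_1A[\log v_1]+v_2A[\log v_2].
\end{equation}
Also, the mean curvature of the equator with respect to $v^{-2}g_0$ is linear in $v$. The metric $(2+h)^{-2}g_0$ is a spherical cap with $P>0$ and $H>0$.

For $g=g_u$, the tensor $\oP:=P^\top+\frac12H^2\og$ is given by the formula for $A[u]$, computed intrinsically on $S^n$. Both $P$ and $\oP$ are Codazzi tensors. Hence $T_j:=T_j(P)$ is divergence-free~\cite{Viaclovsky}, as is $T_j(\oP-c\og)$ for each constant $c$. Set
\[ \mH(y):=\int_0^y\sigma_{k-1}\bigl(\oP-\tfrac12s^2\og\bigr)\,ds,\qquad S:=\int_0^HT_{k-2}\bigl(\oP-\tfrac12s^2\og\bigr)\,ds . \]
Write $\oP-\frac12s^2\og=P^\top+\frac12(H^2-s^2)\og$ and use $\int_0^1(\frac{1-s^2}{2})^i\,ds=\frac{i!}{(2i+1)!!}$. Comparison with~\eqref{eqn:Hk} shows that $H_k=\mH(H)$. Define the symmetric form
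\[ Q_g(\phi,\zeta):=\int T_{k-1}(\nabla\phi,\nabla\zeta)\,\dvol_g+\oint S(\onabla\phi,\onabla\zeta)\,\dvol_{\og}. \]
The next lemma is known~\cite{CW18,Chen09}. We recall the computation to make clear that it is valid for every $k$.

\begin{lem}\label{lem:linearization}
 Along $e^{-2t\phi}g$, for any fixed Lipschitz function $\zeta$,
 \[ \left.\frac d{dt}\right|_{t=0}\left\{\int\zeta\sigma_k\,\dvol+\oint\zeta H_k\,\dvol\right\}=-m\left\{\int\zeta\phi\,\sigma_k+\oint\zeta\phi\,H_k\right\}-Q_g(\phi,\zeta). \]
\end{lem}

\begin{proof}
 By~\eqref{eqn:change}, \eqref{eqn:rank_one} and $H_k=\mH(H)$,
 \begin{align*}
  \dot\sigma_k&=2k\phi\sigma_k+\divg(T_{k-1}\nabla\phi),\\
  \dot H_k&=(2k-1)\phi H_k-T_{k-1}(\eta,\eta)\,\eta\phi+\lp S,\onabla^2\phi\rp .
 \end{align*}
 For tangential $X$ the Codazzi equation gives $P(\eta,X)=-XH$. Therefore
 \[ T_{k-1}(\eta,X)=T_{k-2}(P^\top)(\onabla H,X)=(\divg_{\og}S)(X). \]
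 Now integrate by parts.
\end{proof}

Let $\mE:=(\mS_k-c_{n,k}\omega_n)/m$ if $m\neq0$, and $\mE:=\mF_k$ if $m=0$. Lemma~\ref{lem:linearization} and the symmetry of $Q_g$ give
\begin{equation}\label{eqn:first_variation}
 \left.\frac d{dt}\right|_{t=0}\mE(e^{-2t\phi}g)=-\int\phi\,\sigma_k\,\dvol_g-\oint\phi\,H_k\,\dvol_{\og}.
\end{equation}
Define an increasing function $\Theta$ and the \emph{deficit} $\mD$ by
\[ \Theta(V):=c_{n,k}\,\omega_n\int_1^{(V/\omega_n)^{1/n}}r^{m-1}\,dr,\qquad\mD(g):=\mE(g)-\Theta\bigl(\Vol_{\og}(S^n)\bigr). \]
Whatever the sign of $m$, the inequality to be proved is $\mD\geq0$.

For $u\in C^2(S^N)$, let $E(u)$ be the sum of the values of $\mE(g_u)$ on the two hemispheres, which we identify by reflection. The functional $E$ is continuous on $C^2$. Since $\mH$ is odd, the boundary terms in~\eqref{eqn:first_variation} cancel, and
\begin{equation}\label{eqn:dE}
 \left.\frac d{dt}\right|_{t=0}E(u+t\phi)=-\int_{S^N}\phi\,e^{-mu}\sigma_k(A[u])\,\dvol_{g_0}.
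\end{equation}
The functionals $\mE$ and $E$ are invariant under the M\"obius groups of the ball and the sphere, respectively. Indeed, \eqref{eqn:first_variation} shows that $\mE(\Phi^\ast g)-\mE(g)$ is independent of $g$. It is therefore a homomorphism to $\bR$ from a group generated by reflections, and so it vanishes. The same argument applies to $E$.

\begin{lem}\label{lem:radial}
 If $g$ is a radial conformal metric on $B^{n+1}$ with $g^{-1}P\in\Gamma_k$, then $\mD(g)\geq0$.
\end{lem}

\begin{proof}
 Write an arbitrary radial metric as $e^{2w(t)}(dt^2+g_{S^n})$, where $t=\log|x|$. Its Schouten tensor has the tangential eigenvalue $a=\frac12e^{-2w}(1-w'^2)$ and the radial eigenvalue $-e^{-2w}w''-a$. Put
 \[ c:=2^{1-k}\binom n{k-1},\qquad W(y):=\int_y^1(s-y)(1-s^2)^{k-1}\,ds . \]
 Then $W''=(1-y^2)^{k-1}$ and $W-yW'=\frac1{2k}(1-y^2)^k$. Evaluating $W$ and its derivatives at $w'$, we find
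 \[ e^{Nw}\sigma_k=c\,e^{mw}\bigl(m(W-w'W')-W''w''\bigr),\qquad e^{nw}H_k-c_{n,k}e^{mw}=c\,e^{mw}W' . \]
 By~\eqref{eqn:first_variation}, the two sides of
 \[ \mD(g)=c\,\omega_n\int_{-\infty}^0e^{mw}W(w')\,dt \]
 have the same first variation among radial metrics. There is no contribution from $t=-\infty$, because $w'=1+O(e^{2t})$ and so $e^{mw}W'=O(e^{Nt})$. Both sides vanish at $dx^2$, so they are equal.

 If $g^{-1}P\in\Gamma_k\subset\Gamma_2$, then $T_1>0$. Hence $a>0$, that is, $|w'|<1$. Since $W\geq0$ on $[-1,1]$, the lemma follows.
\end{proof}

\section{An admissible envelope}\label{sec:envelope}

In this section and the next we work on $(S^N,g_0)$. Set
\[ \mA:=\{u\in C^\infty(S^N):A[u]\in\Gamma_k\},\qquad[u]:=1+\sup\bigl(|\nabla^2u|+|\nabla u|^2\bigr). \]
The goal of this section is the following reduction from $\Lambda_k$ to $\Gamma_k$.

\begin{prop}\label{prop:envelope}
 Let $u_0\in C^\infty(S^N)$ satisfy $\mu_2(A[u_0])>0$, and let $\eps>0$. Then there is a $u\in\mA$ with $u\leq u_0$ and $E(u)\leq E(u_0)+\eps$.
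\end{prop}

Our second derivative estimates all come from one lemma. Its test function is that of S.~Chen~\cite{Chen05}.

\begin{lem}\label{lem:C2}
 Let $u\in C^\infty(S^N)$ and $A=A[u]$. Let $a$ be a field of positive definite matrices of trace one. Suppose that there are constants $K,L\geq0$ with
 \[ \dist(A,\Gamma_2)\leq K,\qquad\lp a,\Delta A+2\nabla_{\nabla u}A\rp\geq-L . \]
 Then $[u]\leq C(N,K)(1+\sqrt L)$.
\end{lem}

\begin{proof}
 The first assumption gives $|A|\leq\tr A+C$, and $\tr A=\Delta u-\frac{N-2}2|\nabla u|^2+\frac N2$. Hence $|\nabla^2u|+|\nabla u|^2\leq C(C+\Delta u)$. It is therefore enough to bound $|\nabla^2u|$ at a maximum point of $Z:=\Delta u+|\nabla u|^2$. Up to errors $O(|\nabla^2u|+|\nabla u|^2)$ from commuting derivatives,
 \begin{align*}
  \lp a,\Delta A\rp&=\lp a,\nabla^2\Delta u\rp+2a^{ij}u_{il}u_{jl}+(2a-g_0)(\nabla u,\nabla\Delta u)-|\nabla^2u|^2,\\
  \lp a,2\nabla_{\nabla u}A\rp&=\lp a,\nabla^2|\nabla u|^2\rp-2a^{ij}u_{il}u_{jl}+(2a-g_0)(\nabla u,\nabla|\nabla u|^2).
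 \end{align*}
 Adding these at a maximum point of $Z$ gives $|\nabla^2u|^2\leq L+C(1+|\nabla^2u|)$.
\end{proof}

It is convenient to use a form of the $\sigma_k$-operator which is defined on all symmetric matrices. For $\ell\in\bR$, let $G=G(A,\ell)$ be the unique number such that
\[ A-GI\in\Gamma_k,\qquad\sigma_k(A-GI)=e^\ell . \]
The function $G$ is smooth. It is concave in $(A,\ell)$, because the concavity of $\log\sigma_k$ makes its hypograph convex. With $T_{k-1}$ and $\sigma_k$ evaluated at $A-GI$,
\begin{equation}\label{eqn:G}
 G_A=\frac{T_{k-1}}{\tr T_{k-1}},\qquad0<-G_\ell=\frac{\sigma_k}{\tr T_{k-1}}\leq Ce^{\ell/k},\qquad G\leq\frac{\tr A}N-\frac{e^{\ell/k}}C .
\end{equation}
The upper bounds are Maclaurin's inequalities. In particular, $G_A$ is positive definite and has trace one.

The equations below are smooth, concave in the Hessian, and uniformly elliptic on bounded sets. So $C^2$ bounds on the solution and the data give $C^{2,\alpha}$ bounds by the Evans--Krylov theorem, and Schauder theory gives higher regularity~\cite[Chapters~6 and~17]{GT}.

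\begin{proof}[Proof of Proposition~\ref{prop:envelope}]
 The set $\Lambda_k$ is not convex, so we work in convex subsets of it which depend on the point. Choose $\kappa>0$ so that $M:=A[u_0]-2\kappa I\in\Lambda_k$ everywhere. For $s\geq\kappa$ define
 \[ F_s(x,A,\ell):=\max_{\theta\geq0}\Bigl\{G\bigl(A-\theta M(x),\ell-\sqrt\theta\bigr)-s\theta^2\Bigr\}. \]
 The expression in braces is concave in $(A,\ell,\theta)$. Its second $\theta$-derivative is at most $-2s$, and its first $\theta$-derivative tends to $+\infty$ as $\theta\to0$. So the maximizer $\theta$ is unique, positive, and smooth in all variables. With $a:=G_A$, it is determined by
 \begin{equation}\label{eqn:theta}
  2s\theta=-\lp a,M\rp-\frac{G_\ell}{2\sqrt\theta}.
 \end{equation}
 Consequently $F_s$ is smooth, is concave in $(A,\ell)$, and satisfies
 \[ \partial_AF_s=a,\qquad\partial_\ell F_s=G_\ell<0,\qquad\partial_sF_s=-\theta^2,\qquad F_s(x,A,\ell)\geq G(A,\ell). \]

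 Taking $\theta=1$ shows that $F_\kappa(x,A[u_0],\ell)>0$ for very negative $\ell$. By~\eqref{eqn:G}, it is negative for large $\ell$. So there is a smooth $\psi$ with $F_\kappa(x,A[u_0],\psi)=0$. Fix $\beta>\max\{m,0\}$ and consider
 \begin{equation}\label{eqn:path}
  F_s(x,A[u_s],\ell)=0,\qquad\ell:=\psi+\beta(u_s-u_0).
 \end{equation}
 The function $u_0$ solves this for $s=\kappa$. The linearized operator $\mathcal L$ is elliptic with zeroth-order coefficient $\beta G_\ell<0$, so it is invertible. Hence the solution extends to a smooth family on a maximal interval $[\kappa,s_\ast)$. Below, constants may depend on $u_0$ and $\beta$, but not on $s$.

 \emph{The $C^0$ estimate.} Differentiating in $s$ gives $\mathcal L\dot u_s=\theta^2$. By the maximum principle $\dot u_s<0$, so $u_s\leq u_0$. At a minimum point of $u_s$ we have $A[u_s]\geq\frac12I$. Hence $G(\frac12I,\ell)\leq0$ there, that is, $e^\ell\geq\sigma_k(\frac12I)$. Thus $u_s$ and $\ell$ are uniformly bounded. Now~\eqref{eqn:G} and~\eqref{eqn:theta} give $s\theta\leq C(1+\theta^{-1/2})$, whence
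 \begin{equation}\label{eqn:theta_small}
  \theta\leq Cs^{-2/3},\qquad s\theta^2\leq Cs^{-1/3}.
 \end{equation}

 \emph{The $C^2$ estimate.} Write $A=A[u_s]$ and regard $\theta$ as a function on $S^N$. Equation~\eqref{eqn:path} says that $G(A-\theta M,\ell-\sqrt\theta)=s\theta^2$. Equivalently,
 \begin{equation}\label{eqn:decomposition}
  A-\theta M-s\theta^2I\in\Gamma_k,\qquad\sigma_k(A-\theta M-s\theta^2I)=e^{\ell-\sqrt\theta}.
 \end{equation}
 In particular, $\dist(A,\Gamma_2)\leq C$. Differentiate the equation once. The terms containing $\nabla\theta$ cancel by~\eqref{eqn:theta}, leaving
 \[ \lp a,\nabla A\rp=\theta\lp a,\nabla M\rp-G_\ell\nabla\ell . \]
 Next apply the Laplacian to the equation and use the concavity of $G$. The terms containing $\Delta\theta$ cancel by~\eqref{eqn:theta}, leaving
 \[ \lp a,\Delta A\rp\geq\Bigl(2s-\frac{G_\ell}{4\theta^{3/2}}\Bigr)|\nabla\theta|^2+\lp a,2\nabla_{\nabla\theta}M+\theta\Delta M\rp-G_\ell\Delta\ell . \]
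 The coefficient of $|\nabla\theta|^2$ is at least $2\kappa$, so this term absorbs the one linear in $\nabla\theta$. Lemma~\ref{lem:C2} therefore applies with $L=C[u_s]$ and gives $[u_s]\leq C$.

 Higher estimates follow on bounded intervals of $s$, so $s_\ast=\infty$. The matrices in~\eqref{eqn:decomposition} stay in a compact subset of $\Gamma_k$. By~\eqref{eqn:theta_small}, we have $u_s\in\mA$ for large $s$.

 \emph{The energy.} By~\eqref{eqn:decomposition}, $A\in\theta M+\Gamma_k\subset\Lambda_k$. Where $A\notin\Gamma_k$, we therefore have $\sigma_k(A)\leq0$. Where $A\in\Gamma_k$, the inequality $G(A,\ell)\leq F_s=0$ gives $\sigma_k(A)\leq e^\ell$. Since $\dot u_s<0$, it follows from~\eqref{eqn:dE} that
 \[ \frac d{ds}E(u_s)\leq-\int e^{\ell-mu_s}\dot u_s=-\frac1{\beta-m}\frac d{ds}\int e^{\ell-mu_s}. \]
 Hence $E(u_s)\leq E(u_0)+(\beta-m)^{-1}\int e^{\psi-mu_0}$. The function $\psi$ does not depend on $\beta$. Take first $\beta$ and then $s$ large.
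\end{proof}

\section{A sharp trace inequality on the sphere}\label{sec:sphere}

In this section we prove the doubled form of the inequality. No symmetry across the equator is required.

\begin{thm}\label{thm:sphere}
 If $u\in C^2(S^N)$ and $A[u]\in\Lambda_k$, then $E(u)\geq2\Theta\bigl(\oint_{S^n}e^{-nu}\bigr)$.
\end{thm}

We begin with a Dirichlet principle, which provides one step of the iteration.

\begin{lem}\label{lem:dirichlet}
 Let $\beta>\max\{m,0\}$ and $\psi\in C^\infty(S^N)$. There is a unique $u\in\mA$ with $\sigma_k(A[u])=e^{\beta u+\psi}$. It satisfies $|u|\leq C$ and $[u]\leq C[\psi]^{1/2}$, where $C$ depends only on $N$, $k$, $\beta$ and $\sup|\psi|$. Moreover, $u$ minimizes
 \[ J(w):=E(w)+\frac1{\beta-m}\int e^{(\beta-m)w+\psi} \]
 over $\mA$.
\end{lem}

\begin{proof}
 The equation is $G(A[u],\ell)=0$ with $\ell=\beta u+\psi$. Comparison with constants bounds $u$, and comparison of two solutions gives uniqueness. With $a=G_A$ we have $\lp a,\nabla A\rp=-G_\ell\nabla\ell$ and $\lp a,\Delta A\rp\geq-G_\ell\Delta\ell$. Lemma~\ref{lem:C2} applies with $L=C([u]+[\psi])$ and gives the bound on $[u]$. The linearization is invertible, and a constant solves the equation when $\psi=0$. The continuity method along $t\psi$ thus gives a solution, and it depends smoothly on $\psi$.

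 Let $w\in\mA$. Put $f_0:=e^{-\beta w}\sigma_k(A[w])$, $f_1:=e^\psi$ and $f_t:=(1-t)f_0+tf_1$. Let $w_t\in\mA$ solve $\sigma_k(A[w_t])=f_te^{\beta w_t}$, so that $w_0=w$ and $w_1=u$. By~\eqref{eqn:dE},
 \begin{align*}
  \frac d{dt}J(w_t)&=(1-t)\int\dot f_t\,e^{(\beta-m)w_t}\dot w_t\\
  &=(1-t)\int e^{-mw_t}\dot w_t\Bigl(\partial_t\sigma_k(A[w_t])-\beta\dot w_t\,\sigma_k(A[w_t])\Bigr)\\
  &=-(1-t)\int\bigl(T_{k-1}(\nabla\dot w_t,\nabla\dot w_t)+\beta\sigma_k\dot w_t^2\bigr)\,\dvol_{g_{w_t}}\leq0 .
 \end{align*}
 The last line is computed in the metric $g_{w_t}$, using the formula for $\dot\sigma_k$ in the proof of Lemma~\ref{lem:linearization}.
\end{proof}

Next we set up the moving spheres. Fix a point $e$ of the equator $S^n$. Write $x=(\tanh\xi)e+(\cosh\xi)^{-1}\omega$, with $\omega$ a unit vector orthogonal to $e$, so that $g_0=(\cosh\xi)^{-2}(d\xi^2+d\omega^2)$. Let $R_s$ be the M\"obius reflection $\xi\mapsto2s-\xi$, and let $D_s$ be the open cap $\{x\cdot e>\tanh s\}$. Then
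\[ R_s^\ast g_0=\rho^2g_0,\qquad h\circ R_s=\rho h,\qquad\rho:=\frac{\cosh\xi}{\cosh(2s-\xi)}, \]
and $\rho>1$ on $D_s$ when $s>0$. Given $u$, we have $R_s^\ast g_u=g_{u^s}$ for $u^s:=u\circ R_s-\log\rho$. Set $w_s:=u-u^s$. This function vanishes on $\partial D_s$.

For any smooth $u$ on $S^N$ or on $S^N_+$,
\begin{equation}\label{eqn:start}
 w_s\geq0\text{ on }D_s\qquad\text{for all large }s .
\end{equation}
To see this, put $U:=u+\log\cosh\xi$, so that $w_s=U(\xi,\omega)-U(2s-\xi,\omega)$. We have $U=|\xi|+O(1)$, and $\partial_\xi U>0$ for $\xi$ larger than some $\xi_0>0$. If $2s-\xi>\xi_0$, then $w_s\geq0$ by monotonicity. Otherwise $w_s\geq2s-2\xi_0-C$.

\begin{lem}\label{lem:symmetry}
 Let $K$ be a smooth positive function on $\bR^2$ such that $K(\rho h,u+\log\rho)>K(h,u)$ whenever $\rho>1$. If $u\in\mA$ solves $\sigma_k^{g_u}=K(h,u)$, then $u$ depends only on $h$.
\end{lem}

\begin{proof}
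 Let $s>0$. On $D_s$, the $\sigma_k$-curvature of $g_{u^s}$ is $K(\rho h,u^s+\log\rho)>K(h,u^s)$. With $\ell(x,u):=\log K(h,u)-2ku$, this gives
 \[ G\bigl(A[u],\ell(x,u)\bigr)=0<G\bigl(A[u^s],\ell(x,u^s)\bigr). \]
 Hence $\mathcal L_sw_s<0$ on $D_s$ for a linear operator $\mathcal L_s$. It is uniformly elliptic with bounded coefficients as long as $s$ is bounded.

 Let $s_\ast\geq0$ be minimal such that $w_s\geq0$ on $D_s$ for all $s\geq s_\ast$; it exists by~\eqref{eqn:start}. Suppose $s_\ast>0$. The strict differential inequality forces $w_{s_\ast}>0$ on $D_{s_\ast}$. For $s$ near $s_\ast$, the set $D_s\cap\{w_s<0\}$ then lies in a thin neighborhood of $\partial D_{s_\ast}$. By the maximum principle in narrow domains~\cite{BN}, it is empty. This contradicts minimality, so $s_\ast=0$.

 Applying this to $e$ and $-e$ shows that $u$ is invariant under reflection in $e^\perp$. These reflections generate $O(n+1)$.
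\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
 Replacing $e^u$ by $e^u+\eps$ makes $\mu_2(A[u])$ positive, by~\eqref{eqn:superadditive} and~\eqref{eqn:monotone}. This is an open condition, so we may also take $u$ smooth. By Proposition~\ref{prop:envelope} and the monotonicity of $\Theta$, it suffices to prove the inequality for $u_0\in\mA$.

 Fix $\eps,\delta>0$ and let $\beta:=m+2n>\max\{m,0\}$. Define
 \[ f:=(h^2+\eps^2)^{-1/2},\qquad q(y):=(y+\delta)^{-1/2}-\delta y,\qquad\mathcal I(u):=\int_{S^N}f\,q(e^{2nu}). \]
 On $[0,\infty)$ the function $q$ is decreasing, $q''>0$, and $|q'|$ lies between two positive constants.

 Given $u_j\in\mA$, put $y_j:=e^{2nu_j}$ and $\psi_j:=\log(f|q'(y_j)|)$. Let $\tilde u_j$ be the solution given by Lemma~\ref{lem:dirichlet} for $\psi_j$. Set $u_{j+1}:=\tilde u_j+c_j$, where $c_j$ is the unique constant for which $\mathcal I(u_{j+1})=\mathcal I(u_0)$. With $\lambda_j:=e^{-\beta c_j}$,
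 \begin{equation}\label{eqn:iteration}
  \sigma_k(A[u_{j+1}])=\lambda_j\,f\,|q'(y_j)|\,e^{\beta u_{j+1}}.
 \end{equation}
 The $\psi_j$ are uniformly bounded, hence so are the $\tilde u_j$. The normalization then bounds the $c_j$. Thus $[u_{j+1}]\leq C[\psi_j]^{1/2}\leq C[u_j]^{1/2}$. So the sequence $u_j$ is bounded in $C^2$, and therefore in $C^{2,\alpha}$.

 By~\eqref{eqn:iteration} and Lemma~\ref{lem:dirichlet}, the function $u_{j+1}$ minimizes $E(w)+\frac{\lambda_j}{2n}\int f|q'(y_j)|e^{2nw}$ over $\mA$. Compare it with $u_j$ and use $\mathcal I(u_{j+1})=\mathcal I(u_j)$ to get
 \begin{align*}
  E(u_j)-E(u_{j+1})&\geq\frac{\lambda_j}{2n}\int f\bigl(q(y_{j+1})-q(y_j)-q'(y_j)(y_{j+1}-y_j)\bigr)\\
  &\geq C^{-1}\int(y_{j+1}-y_j)^2 .
 \end{align*}
 Since $E(u_j)$ is bounded, $y_{j+1}-y_j\to0$ in $L^2$. Along a subsequence, $\lambda_j\to\lambda>0$, and $u_j$ and $u_{j+1}$ converge in $C^2$ to the same function $u$. By~\eqref{eqn:iteration} and elliptic regularity, $u\in\mA$. Moreover $E(u)\leq E(u_0)$, $\mathcal I(u)=\mathcal I(u_0)$, and
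 \[ \sigma_k^{g_u}=\frac{\lambda e^u}{\sqrt{h^2+\eps^2}}\left[\frac12\Bigl(\frac y{y+\delta}\Bigr)^{3/2}+\delta y^{3/2}\right],\qquad y=e^{2nu}. \]
 Both factors increase under $(h,u)\mapsto(\rho h,u+\log\rho)$ when $\rho>1$. By Lemma~\ref{lem:symmetry}, $u$ depends only on $h$.

 Let $V(\vartheta)$ be the $g_u$-volume of the parallel $\{h=\sin\vartheta\}$. A M\"obius dilation commuting with $O(n+1)$ moves any parallel to the equator. Applying Lemma~\ref{lem:radial} to both hemispheres therefore gives $E(u)\geq2\Theta(\max V)$. On the other hand $q(e^{2nu})\leq e^{-nu}$, so
 \[ \mathcal I(u_0)=\mathcal I(u)\leq\int_{-\pi/2}^{\pi/2}\frac{V(\vartheta)\,d\vartheta}{\sqrt{\sin^2\vartheta+\eps^2}}\leq Z_\eps\max V,\qquad Z_\eps:=\int_{-\pi/2}^{\pi/2}\frac{d\vartheta}{\sqrt{\sin^2\vartheta+\eps^2}}. \]
 For small $\delta$ we have $\mathcal I(u_0)>0$, and hence $E(u_0)\geq2\Theta(\mathcal I(u_0)/Z_\eps)$. Letting $\delta\to0$ yields
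 \[ E(u_0)\geq2\Theta\left(Z_\eps^{-1}\int_{S^N}f\,e^{-nu_0}\right). \]
 As $\eps\to0$ we have $Z_\eps\to\infty$, and the measures $Z_\eps^{-1}f\,\dvol_{g_0}$ converge weakly to the volume measure of the equator.
\end{proof}

\section{The inequality on the ball}\label{sec:ball}

The double of a metric with $H>0$ has a corner. We remove it by a deformation in a thin layer, which we use again in Section~\ref{sec:classification}.

Let $r$ be the $g$-distance to $S^n$. Extend functions on $S^n$ to a collar so that they are constant along normal geodesics. Let $\chi$ be a smooth convex function with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[1,\infty)$. Given a function $z$ on the collar which is negative near its inner edge, set $\phi:=\eps\chi(z/\eps)$ and extend $\phi$ by zero. By~\eqref{eqn:change}, the Schouten tensor of $e^{-2\theta\phi}g$, $0\leq\theta\leq1$, is
\begin{equation}\label{eqn:layer}
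 P+\theta\chi'\nabla^2z-\tfrac12(\theta\chi')^2|\nabla z|^2g+\bigl(\theta\eps^{-1}\chi''+(\theta\chi')^2\bigr)\,dz\otimes dz .
\end{equation}
This tensor is at least $P$ provided that
\begin{equation}\label{eqn:convex}
 \nabla^2z\geq\tfrac12|\nabla z|^2g\qquad\text{on }\{z>0\}.
\end{equation}

\begin{prop}\label{prop:inequality}
 If $g\in\mM_k$, then $\mD(g)\geq0$.
\end{prop}

\begin{proof}
 Write $g=v^{-2}g_0$ and add a small multiple of $2+h$ to $v$. By~\eqref{eqn:superadditive}, this reduces us to the case $\mu_2>0$ and $H>0$.

 Take $z:=\eps-Hr+br^2$ with $b$ constant. On $S^n$ we have $\nabla^2r=-H\og$, and so
 \[ \nabla^2z-\tfrac12|\nabla z|^2g=\tfrac12H^2\og-dH\otimes dr-dr\otimes dH+\bigl(2b-\tfrac12H^2\bigr)dr^2 . \]
 Fix $b$ so large that this is positive definite. Then~\eqref{eqn:convex} holds on a collar independent of $\eps$. Thus $g_\eps:=e^{-2\phi}g$ has $\mu_2>0$ for small $\eps$.

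 Since $\eta\phi=H$, the mean curvature of $g_\eps$ vanishes. Writing $g_\eps=g_u$, this means that the normal derivative of $u$ vanishes. So the even extension of $u$ to $S^N$ is $C^2$, and Theorem~\ref{thm:sphere} gives $\mD(g_\eps)\geq0$.

 It remains to let $\eps\to0$. We have $\phi=O(\eps)$, and $\phi$ is supported in a set of volume $O(\eps)$. The unbounded term in~\eqref{eqn:layer} has rank one. Hence the metrics $e^{-2\theta\phi}g$ have $\sigma_k=O(\eps^{-1})$ and $H_k=O(1)$. By~\eqref{eqn:first_variation}, $\mD(g_\eps)=\mD(g)+O(\eps)$.
\end{proof}

\subsection{Failure in the positive $(k-2)$-cone}

The examples are smoothings of a H\"older singularity along a submanifold of codimension $k-1$.

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
 Let $g=(2+h)^{-2}g_0$, so that $P>0$ and $H>0$. Choose a closed submanifold of codimension $k-1$ in the interior, and let $r$ now denote the distance to it. Put
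 \[ \alpha:=\frac{k+1}{k+2},\qquad\rho:=(r^2+\eps^2)^{1/2},\qquad f:=\rho^\alpha . \]
 Near the submanifold, $\nabla^2(r^2/2)=\Pi+O(r)$, where $\Pi$ is an orthogonal projection of rank $k-1$ whose range contains $\nabla r$. For $0\leq t\leq1$, the Schouten tensor of $e^{-2tf}g$ is
 \begin{equation}\label{eqn:example}
  P_t=P+t\alpha\rho^{\alpha-2}\bigl(D+O(r)\bigr)+t^2\alpha^2r^2\rho^{2\alpha-4}\bigl(dr^2-\tfrac12g\bigr),
 \end{equation}
 where $D:=\Pi-(2-\alpha)r^2\rho^{-2}dr^2$. On the range of $\Pi$, the eigenvalues of $D$ are $1$, with multiplicity $k-2$, and
 \[ \kappa:=1-(2-\alpha)r^2\rho^{-2}\in\bigl[-\tfrac1{k+2},1\bigr]. \]
 For such $\kappa$ and $1\leq j\leq k-2$ we have $\sigma_j(D)=\binom{k-2}j+\kappa\binom{k-2}{j-1}>0$. So $D$ stays in a compact subset of $\Gamma_{k-2}$, where $\Gamma_0$ is the set of all symmetric matrices.

 Since $P_t-P=t\alpha\rho^{\alpha-2}(D+O(\rho^\alpha))$, there is a small $r_0$ such that $P_t\in\Gamma_{k-2}$ whenever $r,\eps\leq r_0$. Let $\zeta$ be a cutoff function which equals $1$ on $\{r\leq r_0\}$ and is supported in $\{r<2r_0\}$. For a small fixed $\delta>0$, the metrics $g_\eps:=e^{-2\delta\zeta f}g$ have positive Schouten tensor on $\{r\geq r_0\}$. They agree with $g$ near $S^n$. Thus $g_\eps\in\mC_{k-2}$ and $H^{g_\eps}>0$.

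 Now $\sigma_k(D)=0$ and $T_{k-1}(D)=\kappa(I-\Pi)$. Expanding~\eqref{eqn:example} about $t\alpha\rho^{\alpha-2}D$ gives
 \[ f\,\sigma_k(g^{-1}P_t)=-\frac{N-k+1}2(t\alpha)^{k+1}\kappa\,r^2\rho^{-k-1}+O(\rho^{2-k-\alpha}). \]
 The radial part of the volume element is $(1+O(r))r^{k-2}\,dr$, and $e^{-mtf}=1+O(\rho^\alpha)$. So all error terms contribute $O\bigl(\int\rho^{-\alpha}\,dr\bigr)=O(1)$ to~\eqref{eqn:first_variation}. Integrating over $t\in[0,\delta]$, we obtain for some $c>0$ that
 \[ \mE(g_\eps)=c\int_0^{r_0}\kappa\,r^k\rho^{-k-1}\,dr+O(1)=-\frac c{k+2}\log\frac1\eps+O(1). \]
 The boundary volume is fixed, so $\mD(g_\eps)\to-\infty$.
\end{proof}

\section{Classification of minimizers}\label{sec:classification}

A minimizer may lie on the boundary of $\mM_k$, as the flat metrics do. Its Euler equation must therefore be derived from one-sided variations.

\subsection{The Euler equation}

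\begin{lem}\label{lem:euler}
 Let $g\in\mM_k$ satisfy $\mD(g)=0$. Then $\sigma_k=0$, $H_k$ is a positive constant, $H>0$, and $P^\top\in\oGamma_{k-1}$.
\end{lem}

\begin{proof}
 By Proposition~\ref{prop:inequality}, $g$ minimizes $\mD$ in $\mM_k$. Suppose $\sigma_k\neq0$ at an interior point. Then $\mu_2>0$ there, so all small perturbations supported near that point remain in $\mM_k$. This contradicts~\eqref{eqn:first_variation}. Hence $\sigma_k\equiv0$. Rescaling $g$ then gives
 \begin{equation}\label{eqn:mean}
  \oint(H_k-\lambda)=0,\qquad\lambda:=n\Theta'\bigl(\Vol_{\og}(S^n)\bigr)>0 .
 \end{equation}

 Fix $\delta>0$ and a smooth function $\varphi\geq0$ on $S^n$ with support in $\{H>\delta\}$. Apply the construction of Section~\ref{sec:ball} to $z:=\eps\varphi-\delta r+\delta^2r^2$. On $\{z>0\}$ we have $\varphi>0$, $r=O(\eps)$, and
 \[ dz=-\delta\,dr+O(\eps),\qquad\nabla^2z=\delta H\og+2\delta^2dr^2+O(\eps). \]
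 So~\eqref{eqn:convex} holds for small $\eps$. Also $\eta\phi=\delta\chi'(\varphi)\leq H$. Thus $e^{-2\phi}g\in\mM_k$.

 We compute the deficit of this metric to first order in $\eps$. Use $y:=z/\eps\in(0,\varphi)$ as the normal coordinate in the layer. The tangential part of~\eqref{eqn:layer} is
 \[ \oP-\tfrac12\bigl(H-\theta\delta\chi'(y)\bigr)^2\og+O(\eps). \]
 By~\eqref{eqn:rank_one}, the curvatures of $e^{-2\theta\phi}g$ are therefore
 \[ \sigma_k=\eps^{-1}\theta\delta^2\chi''(y)\,\mH'\bigl(H-\theta\delta\chi'(y)\bigr)+O(1),\qquad H_k=\mH\bigl(H-\theta\delta\chi'(\varphi)\bigr)+O(\eps), \]
 where $H$ and $\mH$ are those of $g$. Since $|dr|=(\eps/\delta+O(\eps^2))|dy|$ along normal geodesics,
 \begin{align*}
  \int\phi\,\sigma_k+\oint\phi\,H_k&=\eps\oint\biggl\{\chi(\varphi)\,\mH\bigl(H-\theta\delta\chi'(\varphi)\bigr)\\
  &\qquad\qquad-\int_0^\varphi\chi\,\frac{d}{dy}\mH(H-\theta\delta\chi')\,dy\biggr\}+O(\eps^2)\\
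  &=\eps\oint\int_0^\varphi\chi'\,\mH(H-\theta\delta\chi')\,dy+O(\eps^2).
 \end{align*}
 From $\theta=0$ to $\theta=1$, the term $\Theta(\Vol)$ changes by $-\eps\lambda\oint\chi(\varphi)+O(\eps^2)$. So $\mD(e^{-2\phi}g)\geq0$ and~\eqref{eqn:first_variation} imply that
 \[ \oint\int_0^1\int_0^\varphi\chi'\,\bigl(\mH(H-\theta\delta\chi')-\lambda\bigr)\,dy\,d\theta\leq0 . \]
 Let $\chi'$ tend to the indicator function of $(0,\infty)$. Since $\varphi$ and $\delta$ are arbitrary, we conclude that at each point of $S^n$,
 \begin{equation}\label{eqn:average}
  \frac1\delta\int_{H-\delta}^H\mH(s)\,ds\leq\lambda\qquad\text{whenever }0<\delta<H .
 \end{equation}
 Letting $\delta\to0$ gives $H_k\leq\lambda$ where $H>0$. Where $H=0$ we have $H_k=0$. By~\eqref{eqn:mean}, $H_k\equiv\lambda$, and so $H>0$ everywhere.

 Finally, suppose $P^\top\notin\oGamma_{k-1}$ at some point. By Lemma~\ref{lem:algebra}(2), the polynomial $\sigma_{k-1}(P^\top+tI)$ has exactly one positive root, so it is negative for small $t>0$. Then $\mH'(s)<0$, and hence $\mH(s)>\lambda$, for $s$ slightly less than $H$. This contradicts~\eqref{eqn:average}.
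\end{proof}

For $g\in\mC_{k-1}$, the equation $\sigma_k=0$ already places $P$ in $\oGamma_k$. In $\mM_k$ this needs an argument.

\begin{lem}\label{lem:branch}
 Let $g\in\mM_k$ satisfy $\sigma_k=0$ on $B^{n+1}$ and $P^\top\in\oGamma_{k-1}$ on $S^n$. Then $g^{-1}P\in\oGamma_k$.
\end{lem}

\begin{proof}
 Suppose that the relatively open set $U:=\{\mu_1<0\}$ is nonempty. Let $j\leq k$ be the largest index such that $\sigma_j\not\equiv0$ on $U$; then $1\leq j<k$. At each point of $U$, at least $k-j$ G{\aa}rding eigenvalues vanish and exactly one is negative. Hence $\sigma_j\leq0$ on $U$, and Lemma~\ref{lem:algebra}(3) gives $T_j\leq0$ on $U$.

 On the relative boundary of $U$ we also have $\sigma_j\geq0$, so $T_j=0$ there. Thus the tensor $T$ which equals $T_j$ on $U$ and zero elsewhere is Lipschitz, and it is divergence-free almost everywhere. On $U\cap S^n$ we have $T(\eta,\eta)=\sigma_j(P^\top)\geq0$. Since $T\leq0$, this forces $T(\eta,\cdot)=0$.

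 Write $g=f^2g_0$. By~\eqref{eqn:change}, in the metric $g$ we have $\nabla^2f=-fP+\frac{1+|\nabla f|^2}{2f}g$. On $U$ we have $\lp T_j,P\rp=(j+1)\sigma_{j+1}=0$. The divergence theorem now gives the contradiction
 \[ 0=\int\lp T,\nabla^2f\rp=(N-j)\int_U\frac{1+|\nabla f|^2}{2f}\,\sigma_j<0 . \qedhere \]
\end{proof}

\subsection{Rigidity}

The next statement is due to X.~Chen and Wei~\cite[Theorem~1]{ChenWei}, and for $k=2$ also to Wu~\cite{Wu}; both use Obata-type identities. To keep the article self-contained we give a different proof, by moving spheres in integral form. For moving spheres with this boundary condition when $\sigma_k>0$, see~\cite{CLL,Wei}.

\begin{prop}\label{prop:rigidity}
 Let $g\in[dx^2]$ satisfy $g^{-1}P\in\oGamma_k$, $\sigma_k=0$, $H>0$, and $H_k=\lambda$ for a constant $\lambda$. Then $g$ is flat.
\end{prop}

\begin{proof}
 We first recall a comparison principle. Let $v_1,v_2>0$ be smooth on the closure of a domain $\Omega$, with $A[\log v_i]\in\partial\Gamma_k$. If $v_1\leq v_2$ on $\partial\Omega$, then $v_1\leq v_2$ in $\Omega$. Otherwise $(v_1+\eps)/v_2$ has an interior maximum for small $\eps>0$. There $A[\log v_2]\geq A[\log(v_1+\eps)]$, and the latter lies in $\Gamma_k$ by~\eqref{eqn:superadditive}. This is a contradiction.

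 After a M\"obius transformation of the ball, we may assume that $\oint x\,\dvol_{\og}=0$; see~\cite[Lemma~B.1]{FL}. Write $g=g_u$, fix $e\in S^n$, and use the notation of Section~\ref{sec:sphere}. Put $w:=w_s$ and $\Sigma_s:=D_s\cap S^n$. The metric $\hat g:=R_s^\ast g$ satisfies the same hypotheses as $g=e^{-2w}\hat g$. Join them by the metrics
 \[ e^{-2\phi}\hat g,\qquad\phi:=\log(1-\theta+\theta e^w),\qquad0\leq\theta\leq1 . \]
 By~\eqref{eqn:superadditive}, all of these have $P\in\oGamma_k$ and $H>0$. Hence they have $T_{k-1}\geq0$ and $P^\top\in\oGamma_{k-1}$, and therefore $S>0$.

 Let $\zeta$ be Lipschitz. Differentiate $\int e^{m\phi}\zeta\sigma_k\,\dvol+\oint e^{m\phi}\zeta H_k\,\dvol$ along this path using Lemma~\ref{lem:linearization}, and integrate in $\theta$. This gives
 \[ \int_0^1Q_{e^{-2\phi}\hat g}\bigl(\partial_\theta\phi,e^{m\phi}\zeta\bigr)\,d\theta=\lambda\oint\bigl(1-e^{(1-2k)w}\bigr)\zeta, \]
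 where the last integral is taken with respect to $\hat g$. Now $d\partial_\theta\phi=e^{w-2\phi}dw$ and $d\phi=\theta e^{w-\phi}dw$, with $0\leq\theta e^{w-\phi}\leq1$. Therefore
 \begin{equation}\label{eqn:weak}
  |\mQ(dw,d\zeta)|\leq|m|\,\mQ(dw,|\zeta|\,dw)+C\oint|w\zeta| .
 \end{equation}
 Here $\mQ(\alpha,\alpha')=\int\mathsf a(\alpha,\alpha')+\oint\mathsf b(\alpha^\top,\alpha'^\top)$, where $\mathsf a$ and $\mathsf b$ are averages of $T_{k-1}$ and $S$ with positive weights. So $\mathsf a\geq0$ and $\mathsf b\geq C^{-1}$. The constants are uniform for bounded $s$. Let $L:=|m|+1$. We use two test functions.

 First let $w_-:=\max\{-w,0\}$, and take $\zeta=1-e^{Lw_-}$ on $D_s$ and $\zeta=0$ elsewhere. Then~\eqref{eqn:weak} gives
 \[ \oint_{\Sigma_s}|\onabla w_-|^2\leq C\oint_{\Sigma_s}w_-^2 . \]
 By the Faber--Krahn inequality, $w\geq0$ on $\Sigma_s$ as soon as $\Sigma_s\cap\{w<0\}$ has small measure.

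 Next suppose that $w\geq0$ on $\Sigma_s$. By comparison, $w\geq0$ on $D_s\cap S^N_+$. Take $\zeta=\varphi^2e^{-Lw}/(w+\eps)$ with $\varphi\in C_c^\infty(D_s)$. For $\alpha:=\varphi e^{-Lw/2}\,d\log(w+\eps)$, inequality~\eqref{eqn:weak} gives
 \[ \mQ(\alpha,\alpha)\leq2\mQ(\alpha,e^{-Lw/2}d\varphi)+C . \]
 So $\oint\varphi^2|\onabla\log(w+\eps)|^2$ stays bounded as $\eps\to0$. By the Poincar\'e inequality, either $w>0$ almost everywhere on $\Sigma_s$, or $w\equiv0$ on $\Sigma_s$. In the second case $\og$ is $R_s$-invariant, and
 \[ 0=\oint x\cdot e\,\dvol_{\og}=\oint_{\Sigma_s}\bigl(\tanh\xi+\tanh(2s-\xi)\bigr)\,\dvol_{\og}. \]
 This is impossible for $s>0$.

 Let $s_\ast\geq0$ be minimal such that $w_s\geq0$ on $\Sigma_s$ for all $s\geq s_\ast$; it exists by~\eqref{eqn:start}. Suppose $s_\ast>0$. Then $w_{s_\ast}>0$ almost everywhere on $\Sigma_{s_\ast}$. For $s$ near $s_\ast$, the set $\Sigma_s\cap\{w_s<0\}$ thus has small measure, so it is empty. This contradicts minimality. Hence $s_\ast=0$ for every $e$, and $u$ is constant on $S^n$. By the comparison principle, $g$ is a constant multiple of $dx^2$.
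\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:critical}]
 The inequalities are Proposition~\ref{prop:inequality}. If equality holds, then $g$ is flat by Lemma~\ref{lem:euler}, Lemma~\ref{lem:branch} and Proposition~\ref{prop:rigidity}. Conversely, by Liouville's theorem a flat metric in $[dx^2]$ is a constant multiple of $\Phi^\ast dx^2$ for a M\"obius transformation $\Phi$ of the ball. The deficit is M\"obius invariant and vanishes on constant multiples of $dx^2$.
\end{proof}

\end{document}
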